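\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\def\pr{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\1{\mathbf{1}}
\def\eps{\varepsilon}
\def\cA{\mathcal{A}}
\def\tx{\tilde x}
\def\tz{\tilde z}
\def\HS{\mathrm{HS}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}
\title[Hard-core lattices and packings of convex bodies]{On hard-core lattices and packings of convex bodies in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every centrally symmetric convex body in $\R^d$ has a lattice packing of density $\Omega(d^2(\log d)^{-2}\cdot 2^{-d})$. The previous bounds valid for all such bodies were of order $d\cdot 2^{-d}$ for lattice packings, due to Schmidt, and of order $d\log d\cdot 2^{-d}$ for arbitrary packings by translates, due to Schildkraut. Up to the logarithmic factor, this extends Klartag's bound for the Euclidean ball to every norm. We also show that these packings are plentiful: a random unimodular lattice has no nonzero point in a symmetric convex body of volume $V$ with probability at least $e^{-O(V)}$, as a Poisson model predicts, for all $V$ up to order $d^2(\log d)^{-2}$.
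\end{abstract}

\maketitle

\section{Packings of convex bodies in high dimensions}
\label{secIntro}

The \textit{lattice packing density} of a convex body $K\subset\R^d$ is
\[
\theta_L(K)=\sup_{\Lambda}\frac{\vol(K)}{\covol(\Lambda)}\,,
\]
where $\Lambda$ ranges over the lattices for which the translates $K+x$, $x\in\Lambda$, have disjoint interiors. Allowing any set of translation vectors gives the \textit{translative packing density} $\theta(K)\ge\theta_L(K)$. A basic problem in the geometry of numbers is to bound these quantities from below for all symmetric bodies $K=-K$, that is, for the unit balls of all norms on $\R^d$.

The Minkowski--Hlawka theorem~\cite{Hlawka} gives $\theta_L(K)\ge 2\cdot2^{-d}$. Schmidt~\cite{Schmidt58,Schmidt63} improved this to $\theta_L(K)=\Omega(d\cdot 2^{-d})$, and to our knowledge no larger order has been obtained for general $K$ in the sixty years since. For translative packings, Schildkraut~\cite{Schildkraut} proved $\theta(K)\ge(\frac12-o(1))\,d\log d\cdot2^{-d}$, extending a theorem of Campos, Jenssen, Michelen, and Sahasrabudhe~\cite{CJMS} from spheres to all norms.

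More is known for special bodies. The $\ell_p$ balls with $p>2$ admit exponentially denser packings~\cite{EOR}. For the Euclidean ball, Klartag~\cite{KlartagPacking} obtained lattice packings of density $\Omega(d^2\cdot2^{-d})$. A further factor $\log\log d$ was gained by Abuya, Gargava, and Zhao~\cite{AGZ} in a sequence of dimensions, and by Gargava, Gr\"obner, and Simkin~\cite{GGS} in all large dimensions. These last three results rest on a Brownian motion in the convex set of quadratic forms whose ellipsoids avoid a given lattice. This leaves the question of whether the exponent $2$ is special to the Euclidean norm.

We show that it is not: $\theta_L(K)\ge d^{2-o(1)}\cdot2^{-d}$ for every symmetric convex body. We fall short of Klartag's order by a factor $(\log d)^2$, so for the ball itself our density bound is not new.

A related treatment of sphere packings is due to Jenssen, Joos, and Perkins~\cite{JJP}. They condition a Poisson process on being a packing, and control the resulting ensemble by a local experiment: insert a test point, resample the configuration near it, and use the fact that two neighbors of the test point are rarely neighbors of each other. This bounds both the density and the number of packings. We study a random lattice conditioned on being a packing, which has $d^2-1$ degrees of freedom where a single particle has $d$. Their geometric estimate lets us treat the short lattice vectors as a Poisson gas (Lemma~\ref{lemPoisson}), a test point is inserted into this gas in Proposition~\ref{propStrain}, and local resampling bounds the partition function in Section~\ref{secEntropy}.

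A lattice has no spatial Markov property, however, so the occupancy inequalities of~\cite{JJP} are not available. In their place we construct an explicit small strain of the lattice. Each lattice point inside $K$ calls for a rank one map that pushes it out through the nearest part of the boundary. We add up these maps and subtract the mean. In suitable coordinates each push disturbs every other point, in the direction that matters, by only about $1/d$ of its own size. So nearly $d^2$ points can be expelled at once. Storing constraints as a sum of rank one matrices is the outer product rule for associative memories, analyzed by McEliece, Posner, Rodemich, and Venkatesh~\cite{MPRV}; for the ball, similar sums are used to fit ellipsoids to random points~\cite{PTVW}. Our coordinates are a variant of Petty's minimal surface area position~\cite{Petty}.

Section~\ref{secModel} defines the model and states the results. Section~\ref{secDensity} proves the density bound (Theorem~\ref{thmDensity}), and Section~\ref{secEntropy} proves the bound on the partition function (Theorem~\ref{thmZ}).

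Throughout, $d$ is larger than a suitable absolute constant, and $o(1)$ terms tend to zero as $d\to\infty$ uniformly in $K$. The letters $c,C$ denote positive absolute constants that may change from line to line. Logarithms are natural and $t_+=\max\{t,0\}$. We write $\|\cdot\|$ and $\|\cdot\|_{\HS}$ for the operator and Hilbert--Schmidt norms, and $\preceq$ for the semidefinite order.

\section{The hard-core lattice model}
\label{secModel}

Let $\Lambda$ be a random lattice of covolume $1$, drawn from the invariant probability measure on $SL_d(\R)/SL_d(\Z)$. For a symmetric convex body $K$, the \textit{hard-core lattice model} is the law of $\Lambda$ conditioned on $\Lambda\cap K=\{0\}$. This event says that the translates of $\frac12K$ by $\Lambda$ are disjoint, in which case they have density $2^{-d}\vol(K)$. The \textit{partition function} of the model is
\[
Z(K)=\pr\big[\Lambda\cap K=\{0\}\big]\,.
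\]

We use the mean value formula of Siegel~\cite{Siegel} and Rogers~\cite{Rogers55}: for $1\le r<d$ and every nonnegative or integrable Borel function $f$,
\begin{equation}\label{eqRogers}
\E\sum_{\substack{y_1,\dots,y_r\in\Lambda\\ \text{linearly independent}}}f(y_1,\dots,y_r)=\int_{(\R^d)^r}f\,.
\end{equation}
This suggests that the pairs $\pm x$ of nonzero lattice points behave like a Poisson process, and so that $Z(K)\approx e^{-\vol(K)/2}$. Schmidt~\cite{Schmidt58} proved this for $\vol(K)\le cd$.

Our bounds involve one parameter from convex geometry. A probability measure on $\R^d$ is \textit{isotropic} if it has mean zero and identity covariance. Let $Q=Q_d\ge1$ be the least number such that
\begin{equation}\label{eqPoincare}
\var f(X)\le Q\cdot \E|\nabla f(X)|^2
\end{equation}
for all isotropic log-concave random vectors $X$ in $\R^d$ and all locally Lipschitz $f$. Klartag~\cite{KlartagKLS} proved that $Q\le C\log d$, and this is the only bound on $Q$ that we use.

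\begin{theorem}\label{thmDensity}
Every symmetric convex body $K\subset\R^d$ satisfies
\[
\theta_L(K)\ge \frac{c\,d^2}{Q\log d}\cdot2^{-d}\,.
\]
In particular, $\theta_L(K)=\Omega\big(d^2(\log d)^{-2}\cdot2^{-d}\big)$.
\end{theorem}

A lattice packs a convex body $K$ exactly when it packs the symmetric body $\frac12(K-K)$, and $\vol(K-K)\le\binom{2d}{d}\vol(K)$ by the Rogers--Shephard inequality~\cite{RS}. So we also obtain a bound without symmetry.

\begin{cor}
Every convex body $K\subset\R^d$ satisfies $\theta_L(K)=\Omega\big(d^{5/2}(\log d)^{-2}\cdot4^{-d}\big)$.
\end{cor}

Our second theorem shows that, over the same range of densities, the Poisson prediction is a lower bound up to the constant in the exponent.

\begin{theorem}\label{thmZ}
Every symmetric convex body $K\subset\R^d$ with $\vol(K)\le c\,d^2/(Q\log d)$ satisfies
\[
Z(K)\ge e^{-C\vol(K)}\,.
\]
\end{theorem}

We end this section with the sense in which the lattice is a Poisson gas. Fix a Borel set $\HH\subset\R^d\setminus\{0\}$ containing exactly one of $x,-x$ for each $x\ne0$. Let $\Lambda^+=\Lambda\cap\HH$, and let $\Pi$ be a Poisson process of intensity $1$ on $\HH$. A \textit{low-degree statistic} is a function of a locally finite set $X\subset\HH$ of the form
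\[
P(X)=\sum_{0\le k\le\sqrt d/5}\ \ \sum_{(x_1,\dots,x_k)\in(X\cap S)^k}P_k(x_1,\dots,x_k)\,,
\]
where $S$ is a bounded Borel set with $\vol(S)\le e^{\sqrt d/10}$ and the $P_k$ are Borel functions with $|P_k|\le e^{d/40}$. The next lemma is a form of the moment estimate of Rogers~\cite{Rogers56}, and we include a proof.

\begin{lemma}\label{lemPoisson}
Every low-degree statistic satisfies $|\E P(\Lambda^+)-\E P(\Pi)|\le e^{-d/20}$.
\end{lemma}

\begin{proof}
By~\cite[Section 3]{JJP}, two independent uniform points of a unit ball are within distance $1$ of each other with probability at most $2(\sqrt3/2)^d$. The Riesz rearrangement inequality~\cite[Theorem 3.7]{LL} then gives, for any $y_0\in\R^d$ and any choice of signs,
\begin{equation}\label{eqSparse}
\int_S\int_S\1_S(y_0\pm y\pm y')\,dy\,dy'\le2(\sqrt3/2)^d\vol(S)^2\,.
\end{equation}

Fix $1\le k\le\sqrt d/5$, and call a $k$-tuple \textit{regular} if its distinct entries are linearly independent. Almost surely all tuples from $\Pi$ are regular. Group the regular tuples according to which entries coincide. For each group, \eqref{eqRogers} and the multivariate Mecke formula~\cite[Theorem 4.4]{LP} express the expected sums of $P_k$ over $\Lambda^+$ and over $\Pi$ as the same integral. So it suffices to show that the expected number of irregular tuples in $(\Lambda^+\cap S)^k$ is at most $e^{-d/10}$.

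View a tuple of lattice vectors as a $d\times k$ matrix. Its row space is a rational subspace $U\subseteq\R^k$, of dimension $r$, say. For each such $U$ fix an integer $r\times k$ matrix $B$ whose rows form a basis of $U\cap\Z^k$. The tuple then equals $YB$, where the $r$ columns of $Y$ are linearly independent vectors of $\Lambda$. Let $B_0$ be an $r\times r$ submatrix of $B$ for which $\ell=|\det B_0|$ is largest, and let $D=B_0^{-1}B$. By Cramer's rule the entries of $D$ lie in $\ell^{-1}\Z\cap[-1,1]$. Since $D$ determines $U$ and contains an identity submatrix, at most $2^k(2\ell+1)^{k^2/4}$ subspaces have a given value of $\ell$.

By \eqref{eqRogers} and the substitution $Y'=YB_0$, the expected number of tuples in $(\Lambda^+\cap S)^k$ with row space $U$ is at most
\[
\ell^{-d}\int_{S^r}\1[\text{all columns of }Y'D\text{ lie in }S]\,dY'\le \ell^{-d}\vol(S)^r\le\ell^{-d}e^{d/50}\,.
\]
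Suppose $\ell=1$, so that the entries of $D$ lie in $\{0,\pm1\}$. If no column of $D$ has two nonzero entries, then every entry of the tuple is, up to sign, one of $r$ independent entries. As all entries lie in $\HH$, the tuple is regular. Otherwise we apply \eqref{eqSparse} to the two corresponding columns of $Y'$, with the others fixed, and gain a factor $2(\sqrt3/2)^d$. Since $k^2/4\le d/100$, the expected number of irregular tuples is at most
\[
2^ke^{d/50}\Big(2\cdot3^{d/100}(\sqrt3/2)^d+\sum_{\ell\ge2}(2\ell+1)^{d/100}\ell^{-d}\Big)\le e^{-d/10}\,,
\]
where we used $\frac1{50}+\frac{\log3}{100}-\log\frac2{\sqrt3}<-0.11$.
\end{proof}

\section{A lower bound on the lattice packing density}
\label{secDensity}

In this section and the next, $K$ is a symmetric convex body whose volume $V$ satisfies
\begin{equation}\label{eqV}
1\le V\le\frac{\eta\,d^2}{Q\log d}\,.
\end{equation}
Here $\eta\in(0,1)$ is an absolute constant to be fixed in the proof of Proposition~\ref{propStrain}. No constant chosen before that point depends on it.

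We first choose coordinates. The measure $dx=d\vol$ stays fixed, but we are free to choose the inner product on $\R^d$. Given one, let $h_K(u)=\max_{x\in K}\langle x,u\rangle$ and
\[
\rho(x)=\max_{|u|=1}\big(\langle x,u\rangle-h_K(u)\big)\,,
\]
and let $\nu(x)$ be a Borel choice of maximizer. Thus $\rho$ is the signed distance to $\partial K$, negative inside $K$, and $\nu(x)$ is the outer normal at a nearest boundary point. The function $\rho$ is even, convex, and Lipschitz, and
\begin{equation}\label{eqSubgradient}
\rho(x+y)\ge\rho(x)+\langle\nu(x),y\rangle\qquad\text{for all }x,y\,.
\end{equation}
For almost every $x$ the maximizer is unique and equals $\nabla\rho(x)$. In particular the level sets of $\rho$ have measure zero. Put
\[
K_t=\{\rho\le t\},\qquad w=(1-\rho)_+,\qquad m=\max\{1,\rho\}=\rho+w\,.
\]
We will push each lattice point $x$ a distance $w(x)$ in the direction $\nu(x)$. The following lemma spreads these directions evenly.

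\begin{lemma}\label{lemPosition}
The inner product can be chosen so that
\begin{equation}\label{eqGrowth}
\vol(K_t)\le Ve^{t}\quad\text{and}\quad\vol(K_{-t})\le Ve^{-t/5}\qquad\text{for all }t\ge0\,,
\end{equation}
and
\begin{equation}\label{eqNormals}
\int w^2\,\nu\nu^T\,dx\preceq\frac{CV}{d}\,I\,.
\end{equation}
\end{lemma}

\begin{proof}
We begin with two facts that hold for any inner product. For $s>0$ let $T(x)=x+s\nu(x)$. The definition of $\rho$ gives $\rho(Tx)=\rho(x)+s$, with $\nu(x)$ the unique maximizer at $Tx$. By \eqref{eqSubgradient} we have $\langle\nu(x)-\nu(y),x-y\rangle\ge0$, so $|Tx-Ty|\ge|x-y|$. Hence taking preimages under $T$ does not increase volume, and for every Borel $f\ge0$,
\begin{equation}\label{eqShift}
\int f(\rho+s,\nu)\,dx\le\int f(\rho,\nu)\,dx\,.
\end{equation}
It follows that the nondecreasing function $v(t)=\vol(K_t)$ has nondecreasing increments, and so is convex. It is also log-concave, by the Brunn--Minkowski inequality. Therefore it is differentiable at $0$, and $a=v'(0)/V>0$ satisfies
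\begin{equation}\label{eqSandwich}
V(1+at)\le v(t)\le Ve^{at}\qquad\text{for all }t\in\R\,.
\end{equation}

Now let $E$ be the unit ball of the inner product, and define
\[
\Phi(E)=\int_{\R^d\setminus K}(3-\rho)_+\,dx-\frac12\int_K\rho^2\,dx=\int_0^3(v(t)-V)\,dt-\int_0^\infty t\,v(-t)\,dt\,.
\]
This is a continuous function of the centered ellipsoid $E$. It is negative when $E$ is small. It is positive when $\diam E$ is large in a fixed reference metric, since then $v(1)=\vol(K+E)$ is large while $|\rho|\le\diam K/\diam E$ on $K$. By compactness there is an $E$ of largest volume subject to $\Phi(E)\le0$. We use its inner product.

Let $H$ be a symmetric matrix. The signed distance associated with $e^{\eps H}E$ is
\[
\max_{|u|=1}\frac{\langle x,u\rangle-h_K(u)}{|e^{\eps H}u|}\,.
\]
It is within a factor $e^{|\eps|\|H\|}$ of $\rho(x)$, and its derivative at $\eps=0$ is $-\rho\langle H\nu,\nu\rangle$ wherever the maximizer is unique. By dominated convergence, the derivative of $\Phi(e^{\eps H}E)$ at $\eps=0$ is $\tr(HM_0)$, where
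\[
M_0=\int\omega(\rho)\,\nu\nu^T\,dx\,,\qquad\omega(t)=t^2\1_{t<0}+t\,\1_{0<t<3}\,.
\]
If $\tr H>0$, then $\Phi(e^{\eps H}E)>0$ for all $\eps>0$ by the choice of $E$. So $\Phi(E)=0$, and $\tr(HM_0)\ge0$ whenever $\tr H>0$. The latter forces $M_0$ to be a multiple of the identity.

Combining $\Phi(E)=0$ with \eqref{eqSandwich} gives
\[
\frac{9a}{2}\le\frac1{a^2}\qquad\text{and}\qquad\frac1{6a^2}\le3(e^{3a}-1)\,.
\]
Thus $1/5\le a\le1$, which proves \eqref{eqGrowth}. In turn \eqref{eqGrowth} gives $\tr M_0\le CV$, so $M_0\preceq(CV/d)I$. Finally $w^2\le4\omega(\rho)+4\omega(\rho+2)$, so by \eqref{eqShift} the integral in \eqref{eqNormals} is at most $8M_0$.
\end{proof}

Fix this inner product. We need a second Euclidean structure, in which the lattice points themselves are nearly orthogonal. By \eqref{eqGrowth},
\begin{equation}\label{eqMass}
\int e^{-2\rho_+}\,dx\le2V\qquad\text{and}\qquad\int(w^2+w^4)\,dx\le CV\,.
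\end{equation}
Let $\mu$ be the probability measure with density proportional to $e^{-2\rho_+}$, so that
\begin{equation}\label{eqCompare}
dx\le2Ve^{2\rho_+}\,d\mu\,.
\end{equation}
Let $\Sigma$ be the covariance matrix of $\mu$, and write $\tx=\Sigma^{-1/2}x$. Under $\mu$ the vector $\tx$ is isotropic and log-concave. We use two tail bounds. By Gromov and Milman~\cite{GM}, \eqref{eqPoincare} implies that every $1$-Lipschitz function $f$ of $\tx$ satisfies
\begin{equation}\label{eqConc}
\mu\big(|f-\textstyle\int f\,d\mu|\ge s\big)\le Ce^{-cs/\sqrt Q}\,.
\end{equation}
By Paouris~\cite{Paouris},
\begin{equation}\label{eqPaouris}
\mu(|\tx|\ge Cs)\le e^{-s}\qquad\text{for all }s\ge\sqrt d\,.
\end{equation}

The points that we push are those in
\[
R=\big\{x:\ -(\log d)^2\le\rho(x)\le1,\ \ \tfrac12\sqrt d\le|\tx|\le2\sqrt d\,\big\}\,.
\]
Define $g$ by $g\,d\mu=V^{-1}\1_Rw^2\,dx$. By \eqref{eqCompare}, \eqref{eqMass}, and \eqref{eqNormals},
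\begin{equation}\label{eqg}
g\le2e^2w^2\1_R\le C(\log d)^4,\qquad\int g^2\,d\mu\le C,\qquad\int g\,\nu\nu^T\,d\mu\preceq\frac Cd\,I\,.
\end{equation}
The disturbance felt by a test point $z$ will be measured by
\[
N(z)=\|M(z)\|^{1/2},\qquad\text{where}\quad M(z)=\int g(x)\langle\tx,\tz\rangle^2\,\nu(x)\nu(x)^T\,d\mu(x)\,.
\]
Note that $N$ is a supremum of seminorms, and so is a seminorm.

\begin{lemma}\label{lemN}
We have
\[
\textup{(i)}\ \ \Sigma\succeq c\,d\,I,\qquad\textup{(ii)}\ \ N(z)\le\frac{C(\log d)^2}{\sqrt d}\,|\tz|\ \text{ for all }z,\qquad\textup{(iii)}\ \int N^2\,d\mu\le CQ\,.
\]
\end{lemma}

\begin{proof}
(i) Let $|u|=1$. We have $w\ge1$ on $K$ and $\nabla(w^2)=-2w\nu$ almost everywhere. Integrating by parts, and then using Cauchy--Schwarz, \eqref{eqCompare}, and \eqref{eqNormals}, we get
\[
V\le\int w^2\,dx=2\int_{K_1}\langle x,u\rangle\,w\,\langle\nu,u\rangle\,dx\le2\big(2e^2V\langle\Sigma u,u\rangle\big)^{1/2}\Big(\frac{CV}d\Big)^{1/2}\,.
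\]

(ii) Let $|\tz|=1$. By \eqref{eqg}, the points with $|\langle\tx,\tz\rangle|\le(\log d)^2$ contribute at most $C(\log d)^4/d$ to $\|M(z)\|$. By \eqref{eqg} and \eqref{eqConc}, the remaining points contribute at most $\exp(-c(\log d)^{3/2})\le1/d$.

(iii) For a symmetric matrix $B$, \eqref{eqPoincare} gives
\begin{equation}\label{eqQuadratic}
\var_\mu\langle B\tx,\tx\rangle\le4Q\|B\|_{\HS}^2\,.
\end{equation}
Let $f\in L^2(\mu)$ and take $B=\int f\cdot(\tx\tx^T-I)\,d\mu$. Then $\|B\|_{\HS}^2$ is the covariance of $f$ and $\langle B\tx,\tx\rangle$, so Cauchy--Schwarz gives $\|B\|_{\HS}^2\le4Q\int f^2\,d\mu$.

The $(i,j)$ entry of $M(z)$ is $\langle B_{ij}\tz,\tz\rangle$, where $B_{ij}=\int g\nu_i\nu_j\,\tx\tx^T\,d\mu$. Applying the previous inequality with $f=g\nu_i\nu_j$ and using \eqref{eqg},
\[
\sum_{i,j}\|B_{ij}\|_{\HS}^2\le2d\,\Big\|\int g\,\nu\nu^T\,d\mu\Big\|_{\HS}^2+8Q\int g^2\,d\mu\le CQ\,.
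\]
Let $\overline M=\int M\,d\mu$. By \eqref{eqQuadratic} we now have $\int\|M-\overline M\|_{\HS}^2\,d\mu\le CQ^2$. Also $\overline M=\int g|\tx|^2\nu\nu^T\,d\mu\preceq CI$, since $|\tx|^2\le4d$ on $R$. Hence $\int\|M\|\,d\mu\le CQ$.
\end{proof}

Given a constant $C_1\ge1$, call $z\in\R^d$ \textit{typical} if
\begin{enumerate}
\item[(T1)] $z\in R$ or $\rho(z)>1$;
\item[(T2)] $|\tz|\le C_1(\sqrt d+m(z))$;
\item[(T3)] $N(z)^2\le C_1Q\,m(z)$ or $m(z)>\sqrt d$.
\end{enumerate}

\begin{lemma}\label{lemTypical}
There is an absolute constant $C_1$ for which the points that are not typical form a set of volume $o(1)$.
\end{lemma}

\begin{proof}
Recall that $V\le d^2$. By \eqref{eqPoincare}, the mean of $|\tx|$ lies between $\sqrt{d-Q}$ and $\sqrt d$. So \eqref{eqGrowth}, \eqref{eqCompare}, and \eqref{eqConc} show that (T1) fails on a set of volume at most
\[
Ve^{-(\log d)^2/5}+CVe^{-c\sqrt{d/Q}}=o(1)\,.
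\]
For an integer $j\ge1$, consider the shell $\{j\le m<j+1\}$, on which $dx\le2Ve^{2j+2}d\mu$. If $C_1$ is large, then by \eqref{eqPaouris} the part of the shell where (T2) fails has $\mu$-measure at most $e^{-3(\sqrt d+j)}$.

Condition (T3) can fail only if $j\le\sqrt d$. If $C_1$ is large, then by Lemma~\ref{lemN}(iii) its failure implies $N\ge\int N\,d\mu+\sqrt j$. Lemma~\ref{lemN}(ii) bounds the Lipschitz constant of the seminorm $N$ as a function of $\tz$. So by \eqref{eqConc} this event has $\mu$-measure at most $C\exp(-\sqrt j\,d^{1/3})\le C\exp(-jd^{1/12})$. Summing over $j$ completes the proof.
\end{proof}

Fix this $C_1$ and let $J=\lfloor\sqrt d/20\rfloor$. Call $z$ \textit{near} if $m(z)<J+1$, and \textit{far} otherwise. By (T2), a typical point satisfies
\begin{equation}\label{eqNearFar}
|\tz|\le2C_1\sqrt d\ \text{ if it is near},\qquad|\tz|\le21C_1m(z)\ \text{ if it is far}.
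\end{equation}

We can now define the strain. For $x\in\R^d$ and a locally finite set $X\subset\HH$, let
\[
F(x)=\1_R(x)\,w(x)\,\frac{\nu(x)\,\tx^T}{|\tx|^2}\,,\qquad Y(X)=\sum_{x\in X}F(x)-\int_\HH F(x)\,dx\,,
\]
with $F(0)=0$. The strain is the linear map $z\mapsto z+Y(\Lambda^+)\tz$. For $x\in R$ we have $F(x)\tx=w(x)\nu(x)$, which is the desired push.

\begin{prop}\label{propStrain}
If $\eta$ is small enough, then with probability at least $3/4$ every point of $\Lambda^+$ is typical and the matrix $Y=Y(\Lambda^+)$ satisfies
\begin{equation}\label{eqMargin}
\rho(z)+\langle\nu(z),Y\tz\rangle\ge m(z)/2\qquad\text{for all }z\in\Lambda^+
\end{equation}
and
\begin{equation}\label{eqSmall}
\|Y\|_{\HS}^2\le CV/d,\qquad\|Y\Sigma^{-1/2}\|_{\HS}\le1/4,\qquad|\tr(Y\Sigma^{-1/2})|\le1/10\,.
\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{lemTypical} and \eqref{eqRogers}, all points of $\Lambda^+$ are typical with probability $1-o(1)$.

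We bound the remaining failure probabilities by Markov's inequality. Each quantity to which we apply it is a polynomial in sums over points of $K_{J+1}$, a set of volume at most $d^2e^{J+1}\le e^{\sqrt d/10}$. The degree is at most $\sqrt d/5$, and the summands and their integrals have norm at most $d^3$. Multiplying out gives kernels bounded by $(Cd^3)^{\sqrt d}\le e^{d/40}$. So each is a low-degree statistic, and Lemma~\ref{lemPoisson} lets us compute its mean with $\Pi$ in place of $\Lambda^+$, at an additive cost of $e^{-d/20}$.

\smallskip
\noindent\textit{The size of the strain.} We have
\[
\E\|Y(\Pi)\|_{\HS}^2=\int_\HH\|F\|_{\HS}^2\,dx\le\frac4d\int w^2\,dx\le\frac{CV}d\,.
\]
Since $F(x)$ has rank at most one, Lemma~\ref{lemN}(i) gives
\[
\E\big(\tr(Y(\Pi)\Sigma^{-1/2})\big)^2\le\|\Sigma^{-1}\|\int_\HH\|F\|_{\HS}^2\,dx\le\frac{CV}{d^2}=o(1)\,.
\]
So the first and third bounds in \eqref{eqSmall} hold with probability at least $9/10$, for a suitable $C$. The second follows from the first and Lemma~\ref{lemN}(i).

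\smallskip
\noindent\textit{Far points.} We have $\|F(x)\|\le b:=C(\log d)^2/\sqrt d$. By \eqref{eqNormals}, $\int FF^T\,dx\preceq(CV/d^2)I$. For $|u|=1$, \eqref{eqg} and \eqref{eqQuadratic} give
\[
\int|F(x)u|^2\,dx\le\frac{16V}{d^2}\int g\,\langle\tx,u\rangle^2\,d\mu\le\frac{CV}{d^2}(1+4Q)^{1/2}\,.
\]
By \eqref{eqV}, both $\int_\HH FF^T$ and $\int_\HH F^TF$ therefore have norm at most $\sigma^2:=C\eta/\log d$. The matrix Bernstein inequality~\cite[Theorem 1.6]{Tropp} now yields
\[
\pr[\|Y(\Pi)\|>t]\le2d\exp\Big(-\frac{t^2}{2\sigma^2+2bt}\Big)\,.
\]
(That inequality concerns finite sums of independent centered matrices. It applies because $Y(\Pi)$ is the limit in distribution of the centered sum of $n$ independent matrices, each equal to $F$ at a uniform point of $R\cap\HH$ with probability $\vol(R\cap\HH)/n$, and zero otherwise.) Integrating the tail, with $q=2\lceil\log d\rceil$,
\[
\Big(\E\tr\big[(Y(\Pi)Y(\Pi)^T)^{q/2}\big]\Big)^{1/q}\le C(\sigma\sqrt q+bq)\le C\sqrt\eta+o(1)\,.
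\]
The trace is at least $\|Y\|^q$. So if $\eta$ is small, then $\|Y(\Lambda^+)\|\le1/(42C_1)$ with probability $1-o(1)$. On this event \eqref{eqNearFar} gives $|Y\tz|\le m(z)/2$ for every typical far point $z$. As $\rho(z)=m(z)$ for such points, they satisfy \eqref{eqMargin}.

\smallskip
\noindent\textit{Near points.} For typical $z\in\Lambda^+$ we separate the push due to $z$ itself. By (T1),
\[
\rho(z)+\langle\nu(z),Y\tz\rangle=m(z)+\xi(z,\Lambda^+),\qquad\text{where}\quad\xi(z,X)=\langle\nu(z),Y(X\setminus\{z\})\tz\rangle\,.
\]
For $1\le j\le J$, let $S_j$ be the set of typical $z\in\HH$ with $j\le m(z)<j+1$. It suffices to show that with probability $1-o(1)$ we have $|\xi(z,\Lambda^+)|\le j/2$ for all $j$ and all $z\in\Lambda^+\cap S_j$.

Fix $j$, and set $p=2\lceil j/2+\log d\rceil$ and $\beta=20p/j\le100\log d$. Insert a test point $z\in S_j$ into $\Pi$. Then $\xi(z,\Pi)$ is the centered sum over $\Pi$ of the function
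\[
f(x)=\1_R(x)\,w(x)\,\langle\nu(z),\nu(x)\rangle\,\frac{\langle\tx,\tz\rangle}{|\tx|^2}\,.
\]
By (T3) and \eqref{eqV},
\[
\int f^2\,dx\le\frac{16V}{d^2}N(z)^2\le\frac{32C_1\eta\,j}{\log d}\,,
\]
so $\beta^2\int f^2\,dx\le p$ if $\eta$ is small. Write $\langle\tx,\tz\rangle=|\tz|\,\zeta(x)$, with $\zeta=0$ if $z=0$. By \eqref{eqNearFar} we have $|\beta f|\le d^{-1/3}|\zeta|$. Now $e^y-1-y$ is at most $y^2$ for $|y|\le1$, and at most $e^{|y|}$ for all $y$. Hence
\begin{align*}
\log\E e^{\pm\beta\xi(z,\Pi)}&=\int_\HH(e^{\pm\beta f}-1\mp\beta f)\,dx\\
&\le\beta^2\int f^2\,dx+\int_R\1_{|\zeta|>d^{1/3}}\,e^{d^{-1/3}|\zeta|}\,dx\ \le\ p+1\,,
\end{align*}
where the last integral is bounded by \eqref{eqCompare} and \eqref{eqConc}. Using $|y|^p\le(p/e\beta)^pe^{\beta|y|}$, we find
\[
\E\big(2\xi(z,\Pi)/j\big)^p\le(10e)^{-p}\cdot2e^{p+1}\le6e^{-2p}\le6e^{-2j}d^{-4}\,.
\]
Since $\vol(S_j)\le d^2e^{j+1}$, the Mecke formula gives
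\[
\E\sum_{z\in\Pi\cap S_j}\big(2\xi(z,\Pi)/j\big)^p=\int_{S_j}\E\big(2\xi(z,\Pi)/j\big)^p\,dz\le17e^{-j}d^{-2}\,.
\]
The sum on the left is a statistic of degree $p+1\le\sqrt d/5$, and its terms are nonnegative. So the probability that some $z\in\Lambda^+\cap S_j$ has $|\xi(z,\Lambda^+)|>j/2$ is at most $17e^{-j}d^{-2}+e^{-d/20}$. The sum of these bounds over $j\le J$ is $o(1)$.
\end{proof}

It remains to check that the strain barely changes the covolume. Suppose $\|W\|_{\HS}\le1/2$ and $|\tr W|\le1/5$. Then $\det(I+W)>0$, and the AM--GM inequality for the squared singular values gives
\begin{equation}\label{eqDet}
\det(I+W)\le\Big(\frac{\|I+W\|_{\HS}^2}{d}\Big)^{d/2}\le\exp\Big(\tr W+\tfrac12\|W\|_{\HS}^2\Big)<2\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmDensity}]
Scale $K$ so that $V=\eta d^2/(Q\log d)$. Take a lattice $\Lambda$ with the properties in Proposition~\ref{propStrain}, and let $A=I+Y\Sigma^{-1/2}$. By \eqref{eqSubgradient} and \eqref{eqMargin}, $\rho(Az)\ge1/2$ for all $z\in\Lambda^+$. Since $\rho$ is even, $A\Lambda\cap K=\{0\}$. By \eqref{eqSmall} and \eqref{eqDet}, $A\Lambda$ is a lattice of covolume less than $2$. It packs $\frac12K$ with density at least $2^{-d}V/2$.
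\end{proof}

\section{A lower bound on the partition function}
\label{secEntropy}

We express the global quantity as the mean of a local one, a step that has an analogue in~\cite{JJP}. Let $\gamma$ be the standard Gaussian measure on $d\times d$ matrices, and let $\tau=\kappa/\sqrt d$, where $\kappa$ is a small absolute constant. Sample $\Lambda$, and then resample it locally: draw $G$ from $\gamma$ independently, and put
\[
A_G=I+\tau G\Sigma^{-1/2},\qquad\Lambda_G=|\det A_G|^{-1/d}A_G\Lambda\,.
\]
The law of $\Lambda$ is invariant under maps of determinant $\pm1$, so $\Lambda_G$ has the same law as $\Lambda$. With $K'=2^{-1/d}K$, this gives
\begin{equation}\label{eqLocal}
Z(K')=\E\,Z_\Lambda,\qquad\text{where}\quad Z_\Lambda=\gamma\big\{G:\Lambda_G\cap K'=\{0\}\big\}\,.
\end{equation}

We bound the local partition function $Z_\Lambda$ with two facts about a symmetric convex set $\cA$ of matrices. The first is the Khatri--\v Sid\'ak inequality~\cite{Khatri,Sidak}: $\gamma(\cA\cap T)\ge\gamma(\cA)\gamma(T)$ for every symmetric slab $T$. The second follows from symmetry and Jensen's inequality: for every matrix $B$,
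\begin{equation}\label{eqJensen}
\gamma(\cA+B)=e^{-\|B\|_{\HS}^2/2}\int_\cA e^{-\tr(B^TG)}\,d\gamma(G)\ge e^{-\|B\|_{\HS}^2/2}\,\gamma(\cA)\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmZ}]
For a body of volume at most $1/2$ the theorem follows from \eqref{eqRogers} with $r=1$. So after renaming it is enough to show that $Z(K')\ge e^{-CV}$ whenever $K$ satisfies \eqref{eqV}.

By \eqref{eqRogers} and \eqref{eqMass}, the sum $\sum_{z\in\Lambda^+}e^{-4m(z)}$ has mean at most $2V$. So with probability at least $1/2$, this sum is at most $8V$ and $\Lambda$ has the properties in Proposition~\ref{propStrain}. Fix such a lattice. By Lemma~\ref{lemN}(i) we have $\|\Sigma^{-1/2}\|_{\HS}\le C$, so we may choose $\kappa$ with
\[
\kappa\le\frac1{252C_1}\qquad\text{and}\qquad3\kappa\|\Sigma^{-1/2}\|_{\HS}\le\frac14\,.
\]

Let $\cA_0$ be the symmetric convex set of matrices $G$ with $\|G\|\le3\sqrt d$ and $|\tau\tr(G\Sigma^{-1/2})|\le1/10$. The first condition holds with probability $1-o(1)$, by the standard bound on the norm of a Gaussian matrix. So does the second, since the variable in it has variance $O(1/d)$. Thus $\gamma(\cA_0)\ge1/2$.

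For $z\in\Lambda^+$ consider the slab
\[
T_z=\big\{G:\ |\tau\langle\nu(z),G\tz\rangle|\le m(z)/4\big\}\,.
\]
If $z$ is far, then $\cA_0\subseteq T_z$ by \eqref{eqNearFar}. If $z$ is near, then $\tau\langle\nu(z),G\tz\rangle$ is a centered Gaussian with standard deviation $\tau|\tz|\le1/12$, and so
\[
\gamma(T_z)\ge1-e^{-9m(z)^2/2}\ge\exp\big(-2e^{-4m(z)}\big)\,.
\]
Let $\cA=\cA_0\cap\bigcap_{z\in\Lambda^+}T_z$. Inserting the finitely many near constraints one at a time, the Khatri--\v Sid\'ak inequality gives $\gamma(\cA)\ge\frac12e^{-16V}$.

Now let $G\in\cA+Y/\tau$. By \eqref{eqSubgradient} and \eqref{eqMargin}, $\rho(A_Gz)\ge m(z)/4>0$ for all $z\in\Lambda^+$, so $A_G\Lambda\cap K=\{0\}$. By \eqref{eqSmall} and the definition of $\cA_0$, the matrix $W=A_G-I$ has $\|W\|_{\HS}\le1/2$ and $|\tr W|\le1/5$. So $0<\det A_G<2$ by \eqref{eqDet}, and therefore $\Lambda_G\cap K'=\{0\}$. Using \eqref{eqJensen} and \eqref{eqSmall}, we conclude that
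\[
Z_\Lambda\ge\gamma(\cA+Y/\tau)\ge\exp\Big(-\frac{d\,\|Y\|_{\HS}^2}{2\kappa^2}\Big)\cdot\frac12e^{-16V}\ge\frac12e^{-CV}\,.
\]
As $V\ge1$, the theorem follows from \eqref{eqLocal}.
\end{proof}

\subsection{Comparison with the bound for Euclidean balls}

Theorem~\ref{thmDensity} is smaller than Klartag's bound by a factor of order $Q\log d$, and the two factors have separate sources. The factor $Q$ comes from Lemma~\ref{lemN}(iii), where we must allow the normal $\nu(x)$ to be correlated with quadratic functions of $x$. It disappears given the bound $Q=O(1)$ asserted by the Kannan--Lov\'asz--Simonovits conjecture. The factor $\log d$ comes from asking a single strain to succeed at all of the roughly $d^2$ lattice points close to $K$. Applying further strains to the points where the first one fails might remove it, but we have not proved this. We leave open whether $\theta_L(K)=\Omega(d^2\cdot2^{-d})$ for every symmetric convex body.

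\begin{thebibliography}{99}

\bibitem{AGZ}
E.~B. Abuya, N.~Gargava, and Y.~Zhao.
\newblock Stochastically evolving ellipsoids with symmetries.
\newblock arXiv:2606.05105, 2026.

\bibitem{CJMS}
M.~Campos, M.~Jenssen, M.~Michelen, and J.~Sahasrabudhe.
\newblock A new lower bound for sphere packing.
\newblock arXiv:2312.10026, 2023.

\bibitem{EOR}
N.~D. Elkies, A.~M. Odlyzko, and J.~A. Rush.
\newblock On the packing densities of superballs and other bodies.
\newblock {\em Invent. Math.}, 105:613--639, 1991.

\bibitem{GGS}
N.~Gargava, M.~Gr\"obner, and M.~Simkin.
\newblock A cyclotomic gluing construction for lattice sphere packings.
\newblock arXiv:2610.12619, 2026.

\bibitem{GM}
M.~Gromov and V.~D. Milman.
\newblock A topological application of the isoperimetric inequality.
\newblock {\em Amer. J. Math.}, 105:843--854, 1983.

\bibitem{Hlawka}
E.~Hlawka.
\newblock Zur Geometrie der Zahlen.
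\newblock {\em Math. Z.}, 49:285--312, 1943.

\bibitem{JJP}
M.~Jenssen, F.~Joos, and W.~Perkins.
\newblock On the hard sphere model and sphere packings in high dimensions.
\newblock {\em Forum Math. Sigma}, 7:e1, 2019.

\bibitem{Khatri}
C.~G. Khatri.
\newblock On certain inequalities for normal distributions and their applications to simultaneous confidence bounds.
\newblock {\em Ann. Math. Statist.}, 38:1853--1867, 1967.

\bibitem{KlartagKLS}
B.~Klartag.
\newblock Logarithmic bounds for isoperimetry and slices of convex sets.
\newblock {\em Ars Inven. Anal.}, Paper No.~4, 2023.

\bibitem{KlartagPacking}
B.~Klartag.
\newblock Lattice packing of spheres in high dimensions using a stochastically evolving ellipsoid.
\newblock {\em Invent. Math.}, 244:1251, 2026.

\bibitem{LP}
G.~Last and M.~Penrose.
\newblock {\em Lectures on the Poisson Process}.
\newblock Cambridge University Press, 2017.

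\bibitem{LL}
E.~H. Lieb and M.~Loss.
\newblock {\em Analysis}.
\newblock American Mathematical Society, second edition, 2001.

\bibitem{MPRV}
R.~J. McEliece, E.~C. Posner, E.~R. Rodemich, and S.~S. Venkatesh.
\newblock The capacity of the Hopfield associative memory.
\newblock {\em IEEE Trans. Inform. Theory}, 33:461--482, 1987.

\bibitem{Paouris}
G.~Paouris.
\newblock Concentration of mass on convex bodies.
\newblock {\em Geom. Funct. Anal.}, 16:1021--1049, 2006.

\bibitem{Petty}
C.~M. Petty.
\newblock Surface area of a convex body under affine transformations.
\newblock {\em Proc. Amer. Math. Soc.}, 12:824--828, 1961.

\bibitem{PTVW}
A.~Potechin, P.~Turner, P.~Venkat, and A.~S. Wein.
\newblock Near-optimal fitting of ellipsoids to random points.
\newblock In {\em Conference on Learning Theory}, 2023.

\bibitem{Rogers55}
C.~A. Rogers.
\newblock Mean values over the space of lattices.
\newblock {\em Acta Math.}, 94:249--287, 1955.

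\bibitem{Rogers56}
C.~A. Rogers.
\newblock The number of lattice points in a set.
\newblock {\em Proc. London Math. Soc. (3)}, 6:305--320, 1956.

\bibitem{RS}
C.~A. Rogers and G.~C. Shephard.
\newblock The difference body of a convex body.
\newblock {\em Arch. Math.}, 8:220--233, 1957.

\bibitem{Schildkraut}
C.~Schildkraut.
\newblock Lower bounds for sphere packing in arbitrary norms.
\newblock arXiv:2406.07479, 2024.

\bibitem{Schmidt58}
W.~M. Schmidt.
\newblock The measure of the set of admissible lattices.
\newblock {\em Proc. Amer. Math. Soc.}, 9:390--403, 1958.

\bibitem{Schmidt63}
W.~M. Schmidt.
\newblock On the Minkowski--Hlawka theorem.
\newblock {\em Illinois J. Math.}, 7:18--23, 1963.

\bibitem{Sidak}
Z.~\v Sid\'ak.
\newblock Rectangular confidence regions for the means of multivariate normal distributions.
\newblock {\em J. Amer. Statist. Assoc.}, 62:626--633, 1967.

\bibitem{Siegel}
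C.~L. Siegel.
\newblock A mean value theorem in geometry of numbers.
\newblock {\em Ann. of Math. (2)}, 46:340--347, 1945.

\bibitem{Tropp}
J.~A. Tropp.
\newblock User-friendly tail bounds for sums of random matrices.
\newblock {\em Found. Comput. Math.}, 12:389--434, 2012.

\end{thebibliography}
\end{document}
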